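\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\X{\mathsf{X}}
\def\DD{\mathsf{D}}
\def\Rat{\mathcal{R}}
\def\one{\mathbf{1}}
\def\e{\mathrm{e}}
\def\dd{\,\mathrm{d}}
\def\dist{\mathrm{dist}}
\def\Var{\mathrm{Var}}
\def\<{\langle}
\def\>{\rangle}

\title[Existence of the exciton Bose liquid]{Existence of the exciton Bose liquid in the ring--exchange rotor model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ring--exchange rotor model, which was proposed by Paramekanti, Balents and Fisher as a realisation of a Bose metal: a ground state of lattice bosons which is neither superfluid nor insulating. We prove that the predicted phase exists when ring exchange is sufficiently strong. At every filling, the ground state is shown to be compressible and to have gapless excitations along a surface in momentum space. At integer filling, the structure factor and the susceptibility agree with those of the Gaussian theory up to constant factors at all wavevectors, exciton correlations obey upper and lower power--law bounds, and the entanglement entropy exceeds the area law by at least a logarithmic factor. The proof uses an exact duality with an integer--valued height model, a comparison of this model with a discrete Gaussian field, and a multiscale expansion adapted to the conservation laws.
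\end{abstract}

\maketitle

\section{Introduction}
At zero temperature, interacting bosons on a clean two--dimensional lattice normally either condense into a superfluid or lock to the lattice and form an incompressible insulator \cite{FWGF}. A compressible state without a condensate is called a \emph{Bose metal}. In 2002, Paramekanti, Balents and Fisher \cite{PBF} predicted that such a state occurs when bosons move by \emph{ring exchange}, a process in which two particles at opposite corners of a plaquette jump to the other two corners. Their state, the \emph{exciton Bose liquid}, has gapless excitations along lines in the Brillouin zone, which form a `Bose surface' analogous to the Fermi surface of a metal. Its field theory has since become a basic example in the study of fractons and subsystem symmetries \cite{SS}.

The evidence for this phase consists of perturbative stability analyses of a postulated Gaussian theory \cite{PBF,Lake} and of Monte Carlo simulations \cite{PBF,TM}. The prediction is not a consequence of symmetry: the simplest hard--core model with the same conservation laws orders at half filling \cite{SDSS,TM}. To our knowledge, the existence of the phase has not been proved for any model with integer particle numbers.

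In this work, we prove it for the ring--exchange Hamiltonian of \cite{PBF} at strong coupling, and for its analogue in every dimension $d\geq2$. We exclude insulating behaviour at all fillings, and at integer filling we obtain two--sided bounds of the predicted form, together with a violation of the area law for entanglement.

\subsection{The ring--exchange model}
Each site $x$ of the square lattice carries a phase $\phi_x\in\R/2\pi\Z$ and a conjugate particle number $n_x\in\Z$, and
\begin{equation}\label{eq:PBF}
 H=\frac U2\sum_x(n_x-\bar n)^2-K\sum_x\cos\big(\phi_x-\phi_{x+e_1}-\phi_{x+e_2}+\phi_{x+e_1+e_2}\big).
\end{equation}
The number of particles in every row and every column is conserved. If the cosine is replaced by its quadratic approximation and the integrality of $n_x$ is ignored, the normal modes have energies $\sqrt{KU}\,\omega_k$, where
\begin{equation*}
 \omega_k=4\,|\sin(k_1/2)\sin(k_2/2)|.
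\end{equation*}
In this approximation,
\begin{itemize}
\item the density structure factor is $\frac12\sqrt{K/U}\,\omega_k$;
\item the static density susceptibility is $1/U$; and
\item the phase correlation between the four corners of an $\ell_1\times\ell_2$ rectangle decays like $\exp(-c\log\ell_1\log\ell_2)$.
\end{itemize}
For fixed $\ell_2$, the last quantity is the propagator of a particle--hole pair, or \emph{exciton}, and it decays as a power of $\ell_1$. The problem is to decide whether these features survive when integrality is restored.

\subsection{Integer--valued height models}
Plaquette duality \cite{PBF} writes the density as the mixed second difference of an integer--valued height. In an insulator the height is pinned by its discreteness, and in the liquid it fluctuates like a real Gaussian field. The corresponding question for two--dimensional gradient models was answered by Fr\"ohlich and Spencer \cite{FS}; see also \cite{MKP,KP}. More recent results treat non--Gaussian gradient potentials \cite{Lammers,AHPS,DEG}, and Cipriani, Dan and Hazra \cite{CDH} have adapted the method of \cite{FS} to the planar membrane model.

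The height model dual to \eqref{eq:PBF} differs from these in two ways. First, it lives in three space--time dimensions, and its symbol $\theta^2+\omega_k^2$ vanishes on lines. A cluster of defects must therefore satisfy one neutrality condition for each row and each column that it meets. The row and column conditions have to be imposed together: a comparison with independent planar models replaces $\omega_k^2$ by $k_1^2$ or $k_2^2$, and gives no positive bound on the compressibility. Second, time is continuous and the height moves by Poisson jumps, so that no high--temperature Gaussian model is available as a starting point.

We deal with the second difficulty by showing that the weight of a height increment over a suitable time step is exactly a positive mixture of shifted Gaussians. An inequality of Regev and Stephens-Davidowitz \cite{RS} then removes the shifts, and with them the chemical potential. This inequality, and mixtures of centred Gaussians of varying width, were applied to height functions in \cite{AHPS}. For the first difficulty, we give a self--contained version of the expansion of \cite{FS} which uses spin waves supported on single space--time planes.

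\subsection{Entanglement}
The entanglement entropy of free fermions with a Fermi surface is of order $L^{d-1}\log L$ for a region of diameter $L$ \cite{Wolf,GK}. Lai, Yang and Bonesteel \cite{LYB} found the same behaviour for harmonic lattices with a Bose surface, and predicted it for the exciton Bose liquid. We prove a lower bound of this order for the interacting model.

\subsection{Structure and notation}
The model and its dual description are set out in \S\ref{sec:prelim}. Our results, Theorems~\ref{th:lower}, \ref{th:upper} and~\ref{th:ent}, are stated in \S\ref{sec:results}, and are proved in \S\ref{sec:lower}, \S\ref{sec:upper} and \S\ref{sec:ent}.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ inner product and norm, $\one_A$ for an indicator function, and $\nabla_i$ for the forward difference in direction $i$. The letters $c$ and $C$ denote positive constants. They depend only on $d$ in \S\ref{sec:lower}, and may also depend on $K$ and $U$ afterwards.

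\section{Preliminaries}\label{sec:prelim}
\subsection{The lattice and its dual}
Let $d,L\geq2$ and $\Lambda:=\{1,\dots,L\}^d$, and label the unit cells of $\Lambda$ by $\Lambda^*:=\{1,\dots,L-1\}^d$. Define
\begin{equation*}
 D:=\nabla_1\cdots\nabla_d:\R^\Lambda\to\R^{\Lambda^*},\qquad\Omega:=(D^*D)^{1/2},\qquad\Omega_*:=(DD^*)^{1/2}.
\end{equation*}
The adjoint $D^*$ extends a function by zero and applies $\nabla_1^*\cdots\nabla_d^*$. It is injective, and $\|D\|\leq2^d$. Its range consists of the functions which sum to zero along every coordinate line, and $P$ denotes the orthogonal projection onto this range. By taking partial sums, an integer--valued function in the range has an integer--valued preimage.

If $\Delta_N$ and $\Delta_D$ are the non--negative Neumann and Dirichlet Laplacians on $\{1,\dots,L\}$ and $\{1,\dots,L-1\}$, then $\Omega=(\Delta_N^{1/2})^{\otimes d}$ and $\Omega_*=(\Delta_D^{1/2})^{\otimes d}$. In particular, $\Omega$ is diagonal in the cosine basis, with eigenvalues
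\begin{equation*}
 \omega_k=\prod_{i=1}^d2\sin(k_i/2),\qquad k\in\tfrac\pi L\{0,\dots,L-1\}^d.
\end{equation*}

\subsection{The Hamiltonian}
On $L^2((\R/2\pi\Z)^\Lambda)$, let $n_x:=-i\partial/\partial\phi_x$ and $n(f):=\sum_xf(x)n_x$. For $K,U>0$ and a chemical potential $\mu\in\R^\Lambda$, set
\begin{equation*}
 H:=\frac U2\sum_{x\in\Lambda}n_x^2-n(\mu)-K\sum_{p\in\Lambda^*}\cos D\phi(p).
\end{equation*}
Up to a constant, this is \eqref{eq:PBF} when $d=2$ and $\mu\equiv U\bar n$. A \emph{sector} is a set of the form $n^0+D^*\Z^{\Lambda^*}\subset\Z^\Lambda$, on which all line sums are fixed. The operator $H$ preserves each sector. Writing $n=n^0+D^*h$, its restriction acts on $\ell^2(\Z^{\Lambda^*})$ as
\begin{equation}\label{eq:dual}
 H=V(h)-\frac K2\sum_{p\in\Lambda^*}(\mathsf T_p+\mathsf T_p^{-1}),\qquad V(h)=\frac U2\|D^*h\|^2+(\text{an affine function of }h),
\end{equation}
where $\mathsf T_p$ raises $h(p)$ by one. This operator has compact resolvent, and we denote its eigenvalues by $E_0<E_1\leq E_2\leq\cdots$. By the Perron--Frobenius theorem, $E_0$ is simple, with a positive normalised eigenvector $\Psi$. Since $V\to\infty$, the equation $(V(h)-E_0)\Psi(h)=\frac K2\sum_{h'\sim h}\Psi(h')$ shows that $\Psi$ decays faster than any exponential. Expectation in $\Psi$ is written $\<\cdot\>$.

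\subsection{Observables}
For $f\in\R^\Lambda$, let $\nu_f$ be the spectral measure of $H-E_0$ in the vector $\Psi_f:=(n(f)-\<n(f)\>)\Psi$. The \emph{structure factor} and the \emph{susceptibility} are
\begin{equation*}
 S(f):=\int\dd\nu_f=\Var\,n(f),\qquad\chi(f):=2\int\frac{\dd\nu_f(E)}{E}=-\frac{\mathrm d^2}{\mathrm d\lambda^2}E_0(\mu+\lambda f)\Big|_{\lambda=0}.
\end{equation*}
Both depend only on $Pf$. Computing $\frac12\<[n(f),[H,n(f)]]\>$ gives the sum rule
\begin{equation}\label{eq:fsum}
 \int E\dd\nu_f(E)=\frac K2\sum_p|Df(p)|^2\<\cos D\phi(p)\>\leq\frac K2\|\Omega f\|^2.
\end{equation}
The conservation laws give $\<\e^{i(\phi_x-\phi_y)}\>=0$ for $x\neq y$, so single bosons never condense. The phase correlations permitted by symmetry are
\begin{equation*}
 W(m):=\<\cos(m,D\phi)\>=\sum_h\Psi(h)\Psi(h+m),\qquad m\in\Z^{\Lambda^*}.
\end{equation*}
If $B\subset\Lambda^*$ is a box, then $(\one_B,D\phi)$ is the alternating sum of $\phi$ over its $2^d$ corners.

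\section{Main Results}\label{sec:results}
\subsection{Absence of insulating behaviour}
Our first result holds at all fillings, and allows an arbitrary external potential.

\begin{theorem}\label{th:lower}
There exists $g_0$, depending only on $d$, such that the following holds when $K/U\geq g_0$. For every $L$, every $\mu\in\R^\Lambda$ and every sector,
\begin{enumerate}
\item $S(f)\geq(f,\Omega f)$ for all $f\in\R^\Lambda$;
\item $\chi(f)\geq K^{-1}\|Pf\|^2$ for all $f\in\R^\Lambda$; and
\item $W(m)\geq\exp\big(-(m,\Omega_*m)\big)$ for all $m\in\Z^{\Lambda^*}$.
\end{enumerate}
\end{theorem}

Let $\omega_{(1)}\leq\omega_{(2)}\leq\cdots$ be the non--zero eigenvalues of $\Omega$. For constant $\mu$, let $e(\mu):=\lim_{L\to\infty}L^{-d}\inf\operatorname{spec}H$, where the infimum is taken over all sectors. The limit exists because each ring--exchange term has norm $K$, so that cutting $\Lambda$ into smaller boxes changes the energy by a surface term.

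\begin{corollary}\label{th:cor}
Suppose that $K/U\geq g_0$.
\begin{enumerate}
\item In every sector, $E_j-E_0\leq\frac K2\omega_{(j)}$ for $1\leq j\leq(L-1)^d$. In particular, the spectral gap is at most $\frac K2(\pi/L)^d$.
\item The function $e(\mu)+\mu^2/(2K)$ is concave. Hence the density $-e'(\mu)$ increases at a rate of at least $1/K$, and there is no Mott plateau at any filling.
\end{enumerate}
\end{corollary}

\subsubsection*{Strategy of proof}
All three bounds follow from estimates on one ratio of partition functions, associated with the height observed at multiples of a time step $\tau$. We take $K\tau$ large and $U\tau$ small. Proposition~\ref{th:reduction} bounds this ratio below by the same ratio for a discrete Gaussian model with an arbitrarily small stiffness. Proposition~\ref{th:FS} then compares the latter model with a real Gaussian field.

\subsection{The liquid at integer filling}
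By \emph{integer filling} we mean that $\mu\equiv U\bar n$ with $\bar n\in\Z$, and that the sector contains the constant configuration $\bar n$. In this case $\Psi$ is the unique ground state of $H$ on the whole space; see \S\ref{sec:upper}.

\begin{theorem}\label{th:upper}
Suppose that $K/U\geq g_0$ and that the filling is an integer. Then for every $L$ and every $f\in\R^\Lambda$,
\begin{equation}\label{eq:twosided}
 (f,\Omega f)\leq S(f)\leq\tfrac12\sqrt{K/U}\,(f,\Omega f)\qquad\text{and}\qquad\frac{\|Pf\|^2}K\leq\chi(f)\leq\frac{\|Pf\|^2}U.
\end{equation}
Moreover, there exist $c,C>0$, depending only on $d$ and $K/U$, such that for every box $B\subset\Lambda^*$ of $\ell_1\times\cdots\times\ell_d$ cells,
\begin{equation}\label{eq:box}
 \exp\Big(-C\prod_{i=1}^d\log(2\ell_i)\Big)\leq W(\one_B)\leq\exp\Big(-c\prod_{i=1}^d\log(2\ell_i)\Big).
\end{equation}
\end{theorem}

The structure factor thus vanishes on the Bose surface at exactly the predicted rate, and has no Bragg peaks. Excitons have quasi--long--range order, but do not condense.

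\subsubsection*{Strategy of proof}
The lower bounds come from Theorem~\ref{th:lower}. The upper bounds follow from the diamagnetic inequality and the sum rule, and hold for all $K$ and $U$.

\subsection{Violation of the area law}
For even $L$, let $\mathcal S_L$ be the von Neumann entropy of the restriction of $\Psi$ to the half $\{x\in\Lambda\mid x_1>L/2\}$.

\begin{theorem}\label{th:ent}
Under the assumptions of Theorem~\ref{th:upper}, there exists $c>0$ such that $\mathcal S_L\geq cL^{d-1}\log L$ for all sufficiently large even $L$.
\end{theorem}

\subsubsection*{Strategy of proof}
By \eqref{eq:twosided}, the densities on the two sides of the cut are correlated on each of $L^{d-1}$ lines and at each of $c\log L$ scales. An exponential moment bound shows that these correlations contribute additively to the mutual information.

\subsection{Remarks on the model}
\subsubsection*{Coupling}
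Our value of $g_0$ is very large, and the constants in Theorem~\ref{th:lower} are not sharp. For comparison, the simulations of \cite{PBF} place the transition at half filling near $U/K=2.4$.

\subsubsection*{Questions not addressed}
Away from integer filling we prove only the lower bounds, so we do not exclude the coexistence of the liquid with some additional order. We also do not treat single--boson hopping, which breaks the conservation laws. Stability under that perturbation is a separate question, discussed in \cite{PBF,Lake}.

\section{Proof of Theorem~\ref{th:lower}}\label{sec:lower}
\subsection{A comparison principle}
For a positive summable function $F$ on $\Z^N\times\{-1,0,1\}$, define
\begin{equation*}
 \Rat[F]:=\frac{Z_1Z_{-1}}{Z_0^2},\qquad\text{where}\quad Z_\varepsilon:=\sum_{h\in\Z^N}F(h,\varepsilon).
\end{equation*}
We use the main inequality of \cite{RS}: if $Q_0$ is a positive definite quadratic form on $\R^N$ and $\varrho(x):=\sum_{h\in\Z^N}\e^{-Q_0(h+x)}$, then
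\begin{equation}\label{eq:RS}
 \varrho(x)^2\varrho(y)^2\leq\varrho(0)^2\varrho(x+y)\varrho(x-y)\qquad\text{for all }x,y\in\R^N.
\end{equation}

\begin{lemma}\label{th:compare}
\begin{enumerate}
\item If $F=\int F_b\dd\nu(b)$ for a positive measure $\nu$, and $\Rat[F_b]\geq r$ for all $b$, then $\Rat[F]\geq r$.
\item Let $Q$ and $Q'$ be quadratic forms on $\R^N\times\R$ such that $Q$ is positive definite on $\R^N\times\{0\}$ and $Q'-Q$ is non--negative. Then $\Rat[\e^{-Q+l}]\geq\Rat[\e^{-Q'}]$ for every affine function $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the Cauchy--Schwarz inequality. For the second, suppose first that $Q'=Q$. Completing squares, we may write
\begin{equation*}
 Q(h,\varepsilon)=Q_0(h+\varepsilon y)+a\varepsilon^2,\qquad(Q-l)(h,\varepsilon)=Q_0(h+x+\varepsilon y)+a\varepsilon^2+a'\varepsilon+a''.
\end{equation*}
Then $\Rat[\e^{-Q+l}]=\e^{-2a}\varrho(x+y)\varrho(x-y)/\varrho(x)^2$ and $\Rat[\e^{-Q}]=\e^{-2a}\varrho(y)^2/\varrho(0)^2$, so the claim is \eqref{eq:RS}. In general, $\e^{Q'-Q}$ is a Gaussian average of exponentials of linear functions. Hence $\e^{-Q+l}$ is a mixture of functions of the form $\e^{-Q'+l'}$, and (1) applies.
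\end{proof}

\subsection{Mixtures of shifted Gaussians}
The next lemma allows us to apply this principle to non--Gaussian weights.

\begin{lemma}\label{th:mixture}
For every $s>0$ there exists $\delta>0$ with the following property. If $w:\Z\to(0,\infty)$ satisfies
\begin{equation}\label{eq:flat}
 \big|\log w(n+1)-2\log w(n)+\log w(n-1)\big|\leq\delta\qquad\text{for all }n\in\Z,
\end{equation}
then there is a positive measure $\nu$ on $\R$ such that $w(n)=\int\e^{-sn^2/2+bn}\dd\nu(b)$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
Let $\gamma(j):=\e^{-sj^2/4}$ and $\Gamma:=\sum_{j\in\Z}\gamma(j)$. For $a\in\Z$, let $w_a(n):=w(a)\big(w(a+1)/w(a)\big)^{n-a}$. By \eqref{eq:flat}, $|\log(w_a(n)/w(n))|\leq\delta(n-a)^2$, and so
\begin{equation*}
 \sum_a\gamma(n-a)w_a(n)=(\Gamma-\zeta_n)w(n),\qquad\text{with}\quad|\zeta_n|\leq\sum_j\gamma(j)\big(\e^{\delta j^2}-1\big).
\end{equation*}
Choose $\delta$ so small that $|\zeta_n|\leq\e^{-\pi^2/s}$. Since $\frac1\pi\int_0^\pi\cos(\xi j)\dd\xi=\one_{\{0\}}(j)$ for $j\in\Z$, and $w_n(n)=w(n)$, we obtain
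\begin{equation}\label{eq:mix}
 \Gamma w(n)=\sum_a\frac1\pi\int_0^\pi\gamma(n-a)w_a(n)\big[1+\zeta_a\cos(\xi(n-a))\big]\dd\xi.
\end{equation}
If $G$ is a centred Gaussian variable of variance $s/2$, then
\begin{equation*}
 1+\zeta_a\cos(\xi j)=\gamma(j)\,\E\Big[\e^{Gj}\Big(1+\zeta_a\e^{\xi^2/s}\cos(2\xi G/s)\Big)\Big],
\end{equation*}
and the term in round brackets is non--negative. Substituting this into \eqref{eq:mix} expresses $w$ as a positive mixture of the functions $\gamma(n-a)^2w_a(n)\e^{G(n-a)}$. Each of these is a positive multiple of $\e^{-sn^2/2+bn}$ for some $b$.
\end{proof}

The weight to which we apply this is the propagator of a single height. Let $\mathsf T$ be the shift on $\ell^2(\Z)$, and for $J>0$ and $\eta\geq0$, let $w_{J,\eta}(n)$ be the $(0,n)$ matrix element of $\exp\big(\frac J2(\mathsf T+\mathsf T^{-1})-\eta n^2\big)$. Define
\begin{equation}\label{eq:wN}
 p_N(n):=\Big(\frac J{2N}\Big)^{n^2},\qquad w^N(n):=\sum_{\substack{\xi^0,\dots,\xi^N\in\Z\\\xi^0=0,\ \xi^N=n}}\ \prod_{i=1}^Np_N(\xi^i-\xi^{i-1})\,\e^{-\eta(\xi^i)^2/N}.
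\end{equation}
Convolution with $p_N$ equals $\exp\big(\frac J{2N}(\mathsf T+\mathsf T^{-1})\big)+O(N^{-2})$ in operator norm, so $w^N\to w_{J,\eta}$ pointwise by Trotter's formula.

\begin{lemma}\label{th:line}
For every $\delta>0$ there exist $J\geq1$ and $\eta_0>0$ such that $w=w_{J,\eta}$ satisfies \eqref{eq:flat} whenever $\eta\leq\eta_0$.
\end{lemma}

\begin{proof}
Products and convolutions of positive log--concave sequences are log--concave. Hence $w^N$ and $w$ are log--concave, and it remains to bound $w(n+1)w(n-1)/w(n)^2$ from below. Expanding in powers of $J$ gives
\begin{equation*}
 w(n)=\sum_{\substack{a,b\geq0\\a-b=n}}z(a,b),\qquad z(a,b):=\frac{(J/2)^{a+b}}{a!\,b!}M(a,b),\qquad M(a,b):=\E\exp\Big(-\eta\int_0^1\xi(t)^2\dd t\Big),
\end{equation*}
where $\xi$ starts at $0$ and makes $a$ unit jumps upwards and $b$ downwards, at independent uniform times.

Let $a\geq1$, let $\xi$ have $a-1$ upward and $b$ downward jumps, and set
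\begin{equation*}
 X:=\exp\Big(-\eta\int_0^1\xi^2\dd t\Big),\qquad Y:=\int_0^1\exp\Big(-\eta\int_u^1(2\xi+1)\dd t\Big)\dd u.
\end{equation*}
Then $M(a-1,b)=\E X$ and $M(a,b)=\E XY$. The cross term between two additional upward jumps contributes at most $2$ to $\int\xi^2$, so $M(a+1,b)\geq\e^{-2\eta}\,\E XY^2$. The Cauchy--Schwarz inequality gives
\begin{equation*}
 z(a+1,b)z(a-1,b)\geq\e^{-2\eta}\frac a{a+1}z(a,b)^2.
\end{equation*}
If $a-b=n\geq1$ then $a\geq n$, so a second application of the Cauchy--Schwarz inequality, to the sum over $b$, yields
\begin{equation*}
 w(n+1)w(n-1)\geq\e^{-2\eta}\frac n{n+1}w(n)^2.
\end{equation*}
As $w$ is even, this proves \eqref{eq:flat} for $|n|\geq2/\delta$ and $\eta\leq\delta/4$, for any $J$.

Finitely many values of $n$ remain. When $\eta=0$, $w(n)$ is the Bessel function $I_n(J)$, and $I_n(J)/I_0(J)\to1$ as $J\to\infty$. We may therefore choose $J$ large and then $\eta_0$ small to deal with these values.
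\end{proof}

\subsection{Reduction to a discrete Gaussian model}
For an integer $T\geq2$, consider the space--time box
\begin{equation*}
 \X:=\{-T+1,\dots,T-1\}\times\Lambda^*\subset\Z^{d+1},
\end{equation*}
in which $x_0$ is the time coordinate. Functions on $\X$ are always extended by zero, and $h_j$ denotes the restriction of $h$ to time $j$. Define
\begin{equation*}
 \DD h:=(\nabla_0h,D^*h),\qquad(h,Ah):=\|\DD h\|^2,\qquad\kappa:=4+4^d.
\end{equation*}
Thus $A$ is a positive definite operator on $\R^\X$ with $\|A\|\leq\kappa$. Given $g\in\R^\X$ and $m\in\Z^{\Lambda^*}$, set $\mathbf m:=(\one_{\{0\}}\otimes m,0)$, and for $h\in\Z^\X$ let
\begin{align*}
 F_H(h,\varepsilon)&:=\e^{\varepsilon(g,h)}\prod_{j=-T}^{T-1}\e^{-\tau H}\big(h_j+\varepsilon\one_{\{0\}}(j)m,\ h_{j+1}\big),\\
 F_s(h,\varepsilon)&:=\exp\big(\varepsilon(g,h)-\tfrac s2\|\DD h-\varepsilon\mathbf m\|^2\big).
\end{align*}
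Here $\e^{-\tau H}(\cdot,\cdot)$ is the kernel of the semigroup generated by \eqref{eq:dual}.

\begin{proposition}\label{th:reduction}
For every $s>0$ there exist $J\geq1$ and $g_0$, depending only on $s$ and $d$, such that $\Rat[F_H]\geq\Rat[F_s]$ whenever $K/U\geq g_0$ and $\tau=J/K$.
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma~\ref{th:mixture}, and then $J$ and $\eta_0$ from Lemma~\ref{th:line}. Choose $g_0$ so large that $\eta:=4^dU\tau\leq\eta_0$ and $U\tau\leq s/2$.

For $N>J$, replace each kernel $\e^{-\tau H}(y^0,y^N)$ in $F_H$ by its Trotter approximation
\begin{equation}\label{eq:trotter}
 \sum_{y^1,\dots,y^{N-1}\in\Z^{\Lambda^*}}\ \prod_{i=0}^{N-1}\Big[\e^{-\tau V(y^i)/N}\prod_{p\in\Lambda^*}p_N\big(y^{i+1}(p)-y^i(p)\big)\Big].
\end{equation}
As a function of $h$, the intermediate heights and $\varepsilon$, the resulting summand has the form $\e^{-Q+l}$ of Lemma~\ref{th:compare}(2). The sector and the chemical potential appear only in $l$.

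In the $j$th time step we have $y^N=h_{j+1}$. Setting $\xi^i:=y^N-y^{N-i}$,
\begin{equation*}
 \tfrac U2\|D^*y^{N-i}\|^2\leq U\|D^*h_{j+1}\|^2+4^dU\|\xi^i\|^2.
\end{equation*}
By Lemma~\ref{th:compare}(2), $\Rat$ does not increase if we delete $l$ and replace the left--hand side by the right--hand side. The sums over intermediate heights then factorise over cells, and produce
\begin{equation}\label{eq:skeleton}
 \exp\big(\varepsilon(g,h)-U\tau\|D^*h\|^2\big)\prod_{j=-T}^{T-1}\prod_{p\in\Lambda^*}w^N\big(h_{j+1}(p)-h_j(p)-\varepsilon\one_{\{0\}}(j)m(p)\big).
\end{equation}

We now let $N\to\infty$. For every $\lambda$, the quantity $\big(\sum_np_N(n)\e^{\lambda n}\big)^N$ remains bounded. Hence both \eqref{eq:trotter} and $w^N$ decay faster than any exponential of the increment, uniformly in $N$. By dominated convergence, $\Rat[F_H]\geq\Rat[F]$, where $F$ is \eqref{eq:skeleton} with $w_{J,\eta}$ in place of $w^N$.

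By Lemmas~\ref{th:mixture} and~\ref{th:line}, $F$ is a positive mixture of functions
\begin{equation*}
 \exp\big(\varepsilon(g,h)-U\tau\|D^*h\|^2-\tfrac s2\|\nabla_0h-\varepsilon\one_{\{0\}}\otimes m\|^2+l(h,\varepsilon)\big)
\end{equation*}
with $l$ linear. Since $U\tau\leq s/2$, the two parts of Lemma~\ref{th:compare} give $\Rat[F]\geq\Rat[F_s]$.
\end{proof}

\subsection{The multiscale expansion}
For $\sigma\in\R^\X$, define
\begin{equation*}
 \Theta(\sigma):=\sum_{h\in\Z^\X}\exp\big(-\tfrac s2\|\DD(h-\sigma)\|^2\big),\qquad\mathcal E(\sigma):=\sum_b\dist\big(\DD\sigma(b),\Z\big)^2,
\end{equation*}
where $b$ runs over all entries of both components of $\DD\sigma$.

\begin{proposition}\label{th:FS}
There exists $s_0>0$, depending only on $d$, such that $\Theta(\sigma)\geq\Theta(0)\exp\big(-\frac s4\mathcal E(\sigma)\big)$ for all $s\leq s_0$, all $T$ and $L$, and all $\sigma\in\R^\X$.
\end{proposition}

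The proof occupies this subsection. As in \cite{FS}, we write $\Theta$ in terms of a convex combination of products of cosine factors, make their amplitudes small by integrating out spin waves, and conclude by convexity. As in \cite{MKP}, we treat one scale at a time.

\subsubsection*{The initial expansion}
Define $\tilde A$ by $\tilde A^{-1}=(2sA)^{-1}+(2s\kappa)^{-1}$, so that $\tilde A\geq sA$, and let $\tilde\Theta$ be defined like $\Theta$ with $\tilde A$ in place of $sA$. Both functions are even. Applying Lemma~\ref{th:compare}(2) to the two quadratic forms evaluated at $h-\varepsilon\sigma$ gives
\begin{equation}\label{eq:tilde}
 \Theta(\sigma)/\Theta(0)\geq\tilde\Theta(\sigma)/\tilde\Theta(0).
\end{equation}
Let $\psi$ be the centred Gaussian field on $\X$ with covariance $(2sA)^{-1}$. By Poisson summation, $\tilde\Theta(\sigma)$ is a constant multiple of
\begin{equation}\label{eq:Z}
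 \mathcal Z(\sigma):=\E\prod_{x\in\X}\vartheta\big(\psi(x)+\sigma(x)\big),
\end{equation}
where
\begin{equation}\label{eq:theta}
 \vartheta(u):=\sum_{q\in\Z}\e^{-\pi^2q^2/(s\kappa)}\e^{2\pi iqu}=\sum_{q\geq1}2^{-q}\Big[1+2^{q+1}\e^{-\pi^2q^2/(s\kappa)}\cos(2\pi qu)\Big].
\end{equation}

\subsubsection*{Factors and families}
For $1\leq i\leq d$, an \emph{$i$--sheet} is a two--dimensional plane in $\Z^{d+1}$ along which only $x_0$ and $x_i$ vary. A \emph{factor} consists of a \emph{centre} $o\in\X$ and a function
\begin{equation*}
 1+z\cos\big(2\pi(\lambda,\psi)+2\pi(\rho,\sigma)\big),
\end{equation*}
where $z\geq0$, $\rho\in\Z^\X$, and $\lambda$ is a finitely supported real function on $\Z^{d+1}$ which has the same sum as $\rho$ over every sheet. Its \emph{support} is the union of the supports of $\lambda$ and $\rho$, its \emph{radius} is the greatest distance from $o$ to a point of the support, and its \emph{weight} is $z(1+\|\rho\|_{\ell^1})^2$.

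Fix
\begin{equation*}
 N_0:=9^{d+1},\qquad\alpha:=4N_0,\qquad r_{k+1}:=r_k^{3/2},
\end{equation*}
where $r_0$ is a large constant depending only on $d$. The constant $s_0\leq1$ will be chosen after $r_0$.

The \emph{faces} of $\X$ are the hyperplanes $x_0=\pm T$ and $x_i\in\{0,L\}$, on which $\sigma$ vanishes. At level $k$, we call a coordinate of $o$ \emph{far} if it differs by at least $r_{k+1}$ from both of its face values, and we call a direction $i\geq1$ \emph{open} if $o_0$ and $o_i$ are both far. A factor is \emph{balanced at level $k$} if $\rho$ sums to zero over every $i$--sheet, for every open direction $i$.

A \emph{$k$--family} is a finite collection of factors, each labelled either `active' or `retired at level $j$' for some $j<k$, such that:
\begin{enumerate}
\item[(A)] the active factors have distinct centres, radius at most $5r_k$, and weight at most $sr_k^{-6\alpha}$;
\item[(R)] the factors retired at level $j$ are balanced at level $j$, have radius at most $5r_j$ and weight at most $sr_{j+1}^{-3\alpha}$, and their centres are at mutual distance at least $r_{j+1}$.
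\end{enumerate}
For a family $\mathcal F$, let $\mathcal Z_{\mathcal F}(\sigma)$ be the expectation of the product of its factors. If $s$ is small, then \eqref{eq:Z} and \eqref{eq:theta} express $\mathcal Z$ as a countable convex combination of functions $\mathcal Z_{\mathcal F}$, in which each $\mathcal F$ is a $0$--family.

\begin{lemma}\label{th:step}
Let $s$ be sufficiently small, independently of $k$. If $\mathcal F$ is a $k$--family, then the function $\mathcal Z_{\mathcal F}$ is a convex combination of functions $\mathcal Z_{\mathcal F'}$, where each $\mathcal F'$ is a $(k+1)$--family whose active centres are at mutual distance at least $r_{k+1}$.
\end{lemma}

\begin{proof}
Write $r:=r_k$ and $R:=r_{k+1}$. None of the choices below depends on $\sigma$.

\emph{Step 1: merging.} We use the identity of \cite{FS},
\begin{multline}\label{eq:merge}
 (1+z\cos\beta)(1+z'\cos\beta')=\tfrac13(1+3z\cos\beta)+\tfrac13(1+3z'\cos\beta')\\
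 +\tfrac16\big(1+3zz'\cos(\beta+\beta')\big)+\tfrac16\big(1+3zz'\cos(\beta-\beta')\big).
\end{multline}
Each term on the right replaces two factors by one. In the first two terms, one factor is deleted and the weight of the other is tripled. In the last two, the factors \emph{merge}, and the new weight is at most three times the product of the old weights. We call a factor \emph{composite} if it results from at least one merger at the present level, and \emph{simple} otherwise.

We apply \eqref{eq:merge} to the active factors in rounds, indexed by $\ell=2^{-i}R$ for $i=\lceil\log_2R\rceil,\dots,1$. At the start of a round, the centres are at mutual distance at least $\ell$. Call two centres neighbours if their distance is less than $2\ell$. As long as neighbours exist, take the lexicographically first centre which has one, and apply \eqref{eq:merge} to its factor and that of a neighbour. A merged factor is given the first of the two centres.

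Since centres are only ever removed, a centre which has been chosen first is never subsequently chosen as the neighbour in the same round. The largest radius therefore grows by at most $2\ell$ in the round. After all these rounds, the centres are at mutual distance at least $R$, and all radii are at most $5r+2R\leq3R$.

We perform one further round. As long as a simple factor and a composite factor have centres within distance $4R$, we apply \eqref{eq:merge} to them, and give a merged factor the centre of the composite one. At the end, composite factors have radius at most $4R+5r\leq5R$. Moreover,
\begin{equation}\label{eq:isolated}
 \text{the centre of a simple factor is at distance at least $R-5r$ from all other active supports.}
\end{equation}
Indeed, any other active support is covered by balls of radius $5r$ whose centres are at distance at least $R$, and at most one ball of radius $3R$ whose centre is at distance more than $4R$.

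Every application of \eqref{eq:merge} removes one of the two centres involved. By a packing bound, a given centre is therefore involved at most $N_0$ times in each round. There are at most $\log_2R+2$ rounds, and $3^{N_0(\log_2R+2)}\leq R^\alpha$. Charging each tripling to the centre which survives it, we see that a factor formed from $j$ of the original active factors has weight at most
\begin{equation*}
 \big(R^\alpha sr^{-6\alpha}\big)^j=\big(sR^{-3\alpha}\big)^j.
\end{equation*}
Composite factors thus satisfy (A) at level $k+1$. Simple factors which are balanced at level $k$ satisfy (R), and we retire them. It remains to reduce the weights of the other simple factors.

\emph{Step 2: collapsing the retired factors.} For $j<k$, define $\Phi_j:\R^{d+1}\to\R^{d+1}$ as follows. The balls of radius $r_{j+1}/2$ about the centres retired at level $j$ have disjoint interiors, and $\Phi_j$ is the identity outside them. In each such ball, $\Phi_j$ is radial: it sends the concentric ball of radius $10r_j$ to the centre, and maps the radii in $[10r_j,r_{j+1}/2]$ affinely onto $[0,r_{j+1}/2]$. This map moves points by at most $10r_j$, and has Lipschitz constant at most $(1-20r_j/r_{j+1})^{-1}$.

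Let $\Phi:=\Phi_{k-1}\circ\cdots\circ\Phi_0$. If $r_0$ is large, then $10\sum_{i<j}r_i\leq r_j$ for all $j$, and
\begin{equation}\label{eq:Phi}
 |\Phi(x)-x|\leq r,\qquad|\Phi(x)-\Phi(x')|\leq2|x-x'|.
\end{equation}
Furthermore, $\Phi$ is constant on the support of any factor retired at a level $j<k$. This is because $\Phi_{j-1}\circ\cdots\circ\Phi_0$ keeps that support within $6r_j$ of its centre, after which $\Phi_j$ collapses it.

\emph{Step 3: the spin wave.} Consider a simple factor with data $(o,z,\lambda,\rho)$ which is not balanced at level $k$. There are an open direction $i$ and an $i$--sheet $\Pi$ over which $\rho$ sums to a non--zero integer $q$. Let $\varphi(u)$ equal $1$ for $u\leq6r$, equal $0$ for $u\geq R/4$, and be affine in $\log u$ in between. Define
\begin{equation*}
 a(x):=\one_\Pi(x)\,\varphi\big(|\Phi(x)-o|\big).
\end{equation*}
By \eqref{eq:Phi}, $a=\one_\Pi$ within distance $5r$ of $o$, so that $(\lambda,a)=q$. Also, $a$ is supported within distance $R/3$ of $o$. Since $\Pi$ meets $\X$ and $i$ is open, $a$ is supported in $\X$.

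For adjacent points $x,x'\in\Pi$, \eqref{eq:Phi} gives
\begin{equation*}
 |a(x)-a(x')|\leq\frac{C}{(|x-o|+r)\log(R/24r)}.
\end{equation*}
Summing over the two--dimensional set $\Pi$, and using $R/r=R^{1/3}$,
\begin{equation}\label{eq:energy}
 \|\DD a\|^2=\|\nabla_0a\|^2+2^{d-1}\|\nabla_ia\|^2\leq C/\log R.
\end{equation}

We claim that $(\lambda',a)=0$ for every other factor $(o',z',\lambda',\rho')$. If that factor is active or was retired at level $k$, the supports are disjoint by \eqref{eq:isolated}. Suppose instead that it was retired at a level $j<k$, and that its support meets that of $a$. Then $|o'-o|\leq R/2$, and $R/2\geq r_{j+1}$, so direction $i$ is open for $o'$ at level $j$. Hence $\lambda'$ sums to zero over $\Pi$. Since $\Phi$ is constant on the support of $\lambda'$, the claim follows.

\emph{Step 4: integration.} Write $\psi=\psi'+Ga$, where $G:=(\DD a,\DD\psi)/\|\DD a\|^2$. The Gaussian variable $G$ has variance $(2s\|\DD a\|^2)^{-1}$ and is independent of $\psi'$. By the claim, all other factors depend on $\psi'$ alone. Integrating over $G$, we find that the expectation of the product is unchanged, for every $\sigma$, if $z$ and $\lambda$ are replaced by
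\begin{equation*}
 \bar z:=z\exp\Big(-\frac{\pi^2q^2}{s\|\DD a\|^2}\Big),\qquad\bar\lambda:=\lambda-\frac{q}{\|\DD a\|^2}\DD^*\DD a.
\end{equation*}
Here $\DD^*\DD a$ is computed on the whole of $\Z^{d+1}$. It sums to zero over every sheet, so the new data define a factor, and its radius is at most $R/2$. By \eqref{eq:energy}, $\bar z\leq zR^{-c/s}\leq zR^{-3\alpha}$ for small $s$, so this factor satisfies (A) at level $k+1$.

The new support is at distance at least $R/2$ from the centres of all other simple factors, and so does not meet their spin waves. We may therefore treat the unbalanced simple factors one after another, which completes the proof.
\end{proof}

\subsubsection*{Estimating the retired factors}
The following lemma is the point at which we use neutrality in all directions at once.

\begin{lemma}\label{th:retired}
If $r_0$ is large enough, then any family without active factors satisfies
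\begin{equation*}
 12\pi^2\sum z\,\dist\big((\rho,\sigma),\Z\big)^2\leq\tfrac s4\mathcal E(\sigma),
\end{equation*}
where the sum is over its factors.
\end{lemma}

\begin{proof}
Consider a factor retired at level $k$, and let $\mathsf Q$ be the cube of side $4r_{k+1}$ about its centre $o$. Obtain $y$ from $o$ by replacing each coordinate which is not far with its nearest face value. For $x$ in the support of $\rho$ and $I\subset\{1,\dots,d\}$, obtain $x^I$ from $x$ by replacing the coordinates in $I\cup\{0\}$ with those of $y$.

Up to sign, $\sigma(x)-\sigma(x^\emptyset)$ is the sum of $\nabla_0\sigma$ over a segment in $\mathsf Q$, and $\sum_I(-1)^{|I|}\sigma(x^I)$ is the sum of $D^*\sigma$ over a box in $\mathsf Q$. Suppose that $i\in I$. If $i$ is not open, then $x^I$ lies on a face, and $\sigma(x^I)=0$. If $i$ is open, then $x\mapsto\sigma(x^I)$ is constant on $i$--sheets, over each of which $\rho$ sums to zero. In both cases $\sum_x\rho(x)\sigma(x^I)=0$.

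It follows that $(\rho,\sigma)$ is a linear combination of the entries of $\DD\sigma$ in $\mathsf Q$, with integer coefficients of modulus at most $\|\rho\|_{\ell^1}$. By the Cauchy--Schwarz inequality and (R),
\begin{equation*}
 z\,\dist\big((\rho,\sigma),\Z\big)^2\leq Csr_{k+1}^{d+1-3\alpha}\sum_{b\in\mathsf Q}\dist\big(\DD\sigma(b),\Z\big)^2.
\end{equation*}
The cubes at any one level have bounded overlap, by (R). Summing over all factors gives the bound $Cs\,\mathcal E(\sigma)\sum_kr_{k+1}^{d+1-3\alpha}$, and this series tends to zero as $r_0\to\infty$.
\end{proof}

\subsubsection*{Conclusion}
We iterate Lemma~\ref{th:step}. Once $r_{k+1}$ exceeds the diameter of $\X$, at most one active factor remains. At the following level this factor is simple and has no open direction, so it is retired. Thus $\mathcal Z$ is a convex combination of functions $\mathcal Z_{\mathcal F}$ in which every factor is retired, and in particular has $z\leq\frac12$.

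For such $z$, the second derivative of $\beta\mapsto\log(1+z\cos\beta)$ is bounded by $6z$ in modulus. Hence, for all $t\in\R$,
\begin{equation*}
 \sqrt{\big(1+z\cos(\beta+2\pi t)\big)\big(1+z\cos(\beta-2\pi t)\big)}\geq(1+z\cos\beta)\,\e^{-12\pi^2z\,\dist(t,\Z)^2}.
\end{equation*}
The symmetry $\psi\mapsto-\psi$ shows that $\mathcal Z_{\mathcal F}$ is even. By the Cauchy--Schwarz inequality and Lemma~\ref{th:retired},
\begin{equation*}
 \mathcal Z_{\mathcal F}(\sigma)=\sqrt{\mathcal Z_{\mathcal F}(\sigma)\mathcal Z_{\mathcal F}(-\sigma)}\geq\mathcal Z_{\mathcal F}(0)\,\e^{-s\mathcal E(\sigma)/4}.
\end{equation*}
Averaging over $\mathcal F$ and recalling \eqref{eq:tilde} proves Proposition~\ref{th:FS}.\qed

\subsection{Proof of Theorem~\ref{th:lower}}
Fix $s:=\min\{s_0,1/(2\kappa)\}$, and take $J$, $g_0$ and $\tau=J/K$ from Proposition~\ref{th:reduction}.

We first record what happens as $T\to\infty$. The normalised vector $\e^{-T\tau H}\one_{\{0\}}$ converges to $\Psi$ in the graph norm of $H$, which controls multiplication by $\|h\|^2$. Under the probability measure proportional to $F_H(\cdot,0)$, the covariance of $(Df,h_i)$ and $(Df,h_j)$ therefore tends to $\int\e^{-|i-j|\tau E}\dd\nu_f(E)$. Similarly, $\Rat[F_H]\to W(m)^2$ when $g=0$. Finally, $A$ is the sum of $DD^*$ and the Dirichlet Laplacian in time. Writing $\epsilon(\theta):=2-2\cos\theta$, we have, for finitely supported $u:\Z\to\R$ and $v\in\R^{\Lambda^*}$,
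\begin{equation}\label{eq:green}
 \big(u\otimes v,A^{-1}(u\otimes v)\big)\to\int_{-\pi}^\pi|\hat u(\theta)|^2\big(v,(\epsilon(\theta)+DD^*)^{-1}v\big)\frac{\dd\theta}{2\pi}.
\end{equation}
We will also use the formula
\begin{equation}\label{eq:integral}
 \int_{-\pi}^\pi\frac{\omega^2}{\epsilon(\theta)+\omega^2}\frac{\dd\theta}{2\pi}=\frac\omega{\sqrt{4+\omega^2}},\qquad\omega\geq0.
\end{equation}

\subsubsection*{Density fluctuations}
Let $m=0$ and $\sigma:=(sA)^{-1}g$. Completing the square, and using Proposition~\ref{th:FS} with $\mathcal E(\sigma)\leq\|\DD\sigma\|^2$,
\begin{equation*}
 \Rat[F_H]\geq\Rat[F_s]=\e^{(g,A^{-1}g)/s}\,\frac{\Theta(\sigma)^2}{\Theta(0)^2}\geq\e^{(g,A^{-1}g)/(2s)}.
\end{equation*}
Expanding to second order in $g$, the variance of $(g,h)$ is at least $\kappa(g,A^{-1}g)$. Taking $g=u\otimes Df$ and letting $T\to\infty$ gives
\begin{equation}\label{eq:main}
 \sum_{i,j}u(i)u(j)\int\e^{-|i-j|\tau E}\dd\nu_f(E)\geq\kappa\int_{-\pi}^\pi|\hat u(\theta)|^2\Big(f,\frac{\Omega^2}{\epsilon(\theta)+\Omega^2}f\Big)\frac{\dd\theta}{2\pi}.
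\end{equation}
Statement (1) follows from the choice $u=\one_{\{0\}}$, by \eqref{eq:integral} and the bound $4+\Omega^2\leq\kappa$.

For (2), we may assume that $\|Pf\|=1$. Take $u=\one_{\{1,\dots,N\}}$ in \eqref{eq:main}, divide by $N$, and let $N\to\infty$. Since $\coth t\leq1+1/t$, we find
\begin{equation*}
 \kappa\leq\int\coth(\tau E/2)\dd\nu_f(E)\leq S(f)+\chi(f)/\tau.
\end{equation*}
By \eqref{eq:fsum} and the Cauchy--Schwarz inequality, $S(f)\leq2^{d-1}\sqrt{K\chi(f)}$. As $J\geq1$, we obtain $\kappa\leq2^{d-1}\sqrt{K\chi(f)}+K\chi(f)$, which forces $K\chi(f)\geq1$.

\subsubsection*{Phase correlations}
Let $g=0$, and write $\mathbf m=\DD\sigma+\mathbf m^\perp$, where $\mathbf m^\perp$ is orthogonal to $\DD\R^\X$. Since $\mathbf m$ is integer--valued, $\mathcal E(\sigma)\leq\|\mathbf m^\perp\|^2$. Hence
\begin{equation*}
 \Rat[F_H]\geq\Rat[F_s]=\e^{-s\|\mathbf m^\perp\|^2}\,\frac{\Theta(\sigma)^2}{\Theta(0)^2}\geq\e^{-\frac32s\|\mathbf m^\perp\|^2}.
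\end{equation*}
With $u:=\one_{\{1\}}-\one_{\{0\}}$, we have $\|\mathbf m^\perp\|^2=\|m\|^2-\big(u\otimes m,A^{-1}(u\otimes m)\big)$. By \eqref{eq:green} and \eqref{eq:integral}, this tends to $\big(m,\Omega_*(4+\Omega_*^2)^{-1/2}m\big)\leq\frac12(m,\Omega_*m)$. Since $s\leq1$, statement (3) follows.\qed

\subsection{Proof of Corollary~\ref{th:cor}}
For (1), we use the trial states of Feynman \cite{Feynman}. Let $f$ range over the span of the eigenvectors of $\Omega$ belonging to $\omega_{(1)},\dots,\omega_{(j)}$. By Theorem~\ref{th:lower}(1), the vectors $\Psi_f$ form a $j$--dimensional space orthogonal to $\Psi$. By \eqref{eq:fsum}, the Rayleigh quotient of $H-E_0$ on this space is at most $\frac K2\|\Omega f\|^2/(f,\Omega f)\leq\frac K2\omega_{(j)}$. The min--max principle gives the result.

For (2), let $L$ be even and $f(x):=\prod_i\operatorname{sign}\big(x_i-\frac{L+1}2\big)$, so that $Pf=f$ and $\|f\|^2=L^d$. By Theorem~\ref{th:lower}(2), the function $\lambda\mapsto L^{-d}E_0(\mu+\lambda f)+\lambda^2/(2K)$ is concave in every sector, and hence so is its infimum over sectors. Cutting $\Lambda$ into its $2^d$ orthants shows that this infimum converges, as $L\to\infty$, to
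\begin{equation*}
 \tfrac12e(\mu+\lambda)+\tfrac12e(\mu-\lambda)+\lambda^2/(2K).
\end{equation*}
The limit is even and concave in $\lambda$, and so is at most $e(\mu)$. This is midpoint concavity of the continuous function $e(\mu)+\mu^2/(2K)$.\qed

\section{Proof of Theorem~\ref{th:upper}}\label{sec:upper}
Replacing $n_x$ by $n_x-\bar n$, we may assume that $\mu=0$ and $n^0=0$. Then $H$ is a Schr\"odinger operator on a torus, whose ground state is unique and positive. This state is invariant under the addition of a constant to $\phi$ along any coordinate line, so it lies in the chosen sector and equals $\Psi$. It is also invariant under $n\mapsto-n$, so that $\<n(f)\>=0$.

\subsection{Susceptibility and structure factor}
The operator $H-n(f)+\|f\|^2/(2U)$ is obtained from $H$ by introducing the constant vector potential $f/U$. By the diamagnetic inequality $|\nabla|u||\leq|(\nabla-if/U)u|$ (see Theorem~7.21 of \cite{LL}),
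\begin{equation}\label{eq:dia}
 n(f)\leq H-E_0+\frac{\|f\|^2}{2U}\qquad\text{for all }f\in\R^\Lambda.
\end{equation}
Thus $E_0(\lambda f)\geq E_0-\lambda^2\|f\|^2/(2U)$, and so $\chi(f)=\chi(Pf)\leq\|Pf\|^2/U$.

We combine this with the sum rule as in \cite{KLS}. Let $\mathsf S$ be the symmetric operator on the range of $P$ whose quadratic form is $S$. Then
\begin{equation*}
 |(f,\mathsf Sf')|\leq\|(H-E_0)^{1/2}\Psi_f\|\,\|(H-E_0)^{-1/2}\Psi_{f'}\|\leq\tfrac12\sqrt{K/U}\,\|\Omega f\|\,\|f'\|,
\end{equation*}
so $\|\mathsf S\Omega^{-1}\|\leq\frac12\sqrt{K/U}$. The symmetric operator $\Omega^{-1/2}\mathsf S\Omega^{-1/2}$ is similar to $\mathsf S\Omega^{-1}$, so its eigenvalues obey the same bound. Together with Theorem~\ref{th:lower}, this proves \eqref{eq:twosided}.

\subsection{Exponential moments}
The following is a Hamiltonian form of the method of McBryan and Spencer \cite{MS}.

\begin{lemma}\label{th:exp}
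Let $a:[0,\infty)\to\R^\Lambda$ be continuously differentiable, with $a(t)\to0$ as $t\to\infty$ and $\|Da(t)\|_{\ell^\infty}\leq1$ for all $t$. Then
\begin{equation*}
 \log\big\|\e^{n(a(0))}\Psi\big\|\leq\int_0^\infty\Big(\frac{\|\dot a\|^2}{2U}+K\|Da\|^2\Big)\dd t.
\end{equation*}
\end{lemma}

\begin{proof}
The vector $u_t:=\e^{n(a(t))}\Psi$ decays faster than any exponential, and is annihilated by $\e^{n(a)}(H-E_0)\e^{-n(a)}$. The symmetric part of this operator is
\begin{equation*}
 H-E_0-K\sum_p\big(\cosh Da(p)-1\big)\cos D\phi(p).
\end{equation*}
Since $\cosh y-1\leq y^2$ for $|y|\leq1$, we have $(u_t,(H-E_0)u_t)\leq K\|Da\|^2\|u_t\|^2$. By \eqref{eq:dia},
\begin{equation*}
 -\frac{\mathrm d}{\mathrm dt}\log\|u_t\|=\frac{(u_t,n(-\dot a)u_t)}{\|u_t\|^2}\leq K\|Da\|^2+\frac{\|\dot a\|^2}{2U}.
\end{equation*}
Integrating in $t$ gives the result.
\end{proof}

\subsection{Phase correlations}
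In the sine basis, the squared coefficient of the indicator of an interval of $\ell$ points at wavenumber $k$ is at most $CL^{-1}\min\{\ell,1/k\}^2$, and the eigenvalue of $\Delta_D^{1/2}$ is at most $k$. Summing over $k$ and taking products gives $(\one_B,\Omega_*\one_B)\leq C\prod_i\log(2\ell_i)$. The lower bound in \eqref{eq:box} now follows from Theorem~\ref{th:lower}(3).

For the upper bound, define the cut--off functions
\begin{equation}\label{eq:cutoff}
 v_r(u):=\min\big\{1,(2-|u|/r)_+\big\},\qquad r\geq\tfrac12.
\end{equation}
On any translate of $\Z$, they satisfy $\sum v_r\leq Cr$ and $\|\nabla v_r\|^2\leq C/r$. Let $y\in\Lambda$ be the lowest corner of $B$, and let $\mathbf r=(r_1,\dots,r_d)$ range over all vectors of powers of two with $1\leq2r_i\leq\ell_i$. The number $N$ of such vectors is comparable to $\prod_i\log(2\ell_i)$. For $0<\lambda\leq1$, set
\begin{equation*}
 v_{\mathbf r}(x):=\prod_iv_{r_i}(x_i-y_i),\qquad t_{\mathbf r}:=\prod_ir_i,\qquad a(t):=\lambda\sum_{\mathbf r}\e^{-t/t_{\mathbf r}}v_{\mathbf r}.
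\end{equation*}
Each $v_{\mathbf r}$ equals $1$ at $y$ and vanishes at the other corners, so $|(\one_B,Da(0))|=\lambda N$. The functions $Dv_{\mathbf r}$ have disjoint supports, are bounded by $1$, and satisfy $\|Dv_{\mathbf r}\|^2\leq C/t_{\mathbf r}$. Hence $\|Da\|_{\ell^\infty}\leq1$ and $\int\|Da\|^2\dd t\leq C\lambda^2N$. Moreover,
\begin{equation*}
 \int_0^\infty\|\dot a\|^2\dd t=\lambda^2\sum_{\mathbf r,\mathbf r'}\frac{(v_{\mathbf r},v_{\mathbf r'})}{t_{\mathbf r}+t_{\mathbf r'}}\leq C\lambda^2\sum_{\mathbf r,\mathbf r'}\prod_i\frac{\min\{r_i,r_i'\}}{\sqrt{r_ir_i'}}\leq C\lambda^2N.
\end{equation*}
Insert the weights $\e^{\pm n(a(0))}$ into $\sum_h\Psi(h)\Psi(h+\one_B)$, and apply the Cauchy--Schwarz inequality. Using Lemma~\ref{th:exp} for $a$ and $-a$, we obtain
\begin{equation*}
 W(\one_B)\leq\e^{-\lambda N}\big\|\e^{n(a(0))}\Psi\big\|\,\big\|\e^{-n(a(0))}\Psi\big\|\leq\e^{-\lambda N+C\lambda^2N}.
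\end{equation*}
A sufficiently small $\lambda$ gives \eqref{eq:box}. The constants may be taken to depend only on $d$ and $K/U$, since multiplying $H$ by a positive number does not change $\Psi$.\qed

\section{Proof of Theorem~\ref{th:ent}}\label{sec:ent}
We keep the normalisation of \S\ref{sec:upper}, and regard $n$ as a random field with law $\Psi^2$. Write $x=(x_1,y)$ and $u:=x_1-\frac{L+1}2$, and let $n^+$ and $n^-$ be the restrictions of $n$ to $\{u>0\}$ and $\{u<0\}$. Since $\Psi$ is pure, the quantum mutual information between the two halves is $2\mathcal S_L$. Relative entropy does not increase under measurement \cite{Lindblad}, so
\begin{equation}\label{eq:MI}
 2\mathcal S_L\geq I,
\end{equation}
where $I$ is the classical mutual information of $n^+$ and $n^-$.

\subsection{Correlations across the cut}
Let $M\geq2^d$ be an integer to be chosen. For each $j\geq1$ such that $r_j:=(4M)^j$ satisfies $4Mr_j\leq L$, define
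\begin{equation*}
 f_j(u):=v_{Mr_j}(u)-v_{r_j}(u),\qquad f_j^\pm:=f_j\one_{\{\pm u>0\}},
\end{equation*}
with $v_r$ as in \eqref{eq:cutoff}. The function $f_j$ is supported where $r_j<|u|<2Mr_j$, and equals $1$ where $2r_j\leq|u|\leq Mr_j$. For each pair $i=(j,y)$, set
\begin{equation*}
 X_i:=n\big(f_j^+\otimes\one_{\{y\}}\big),\qquad Y_i:=n\big(f_j^-\otimes\one_{\{y\}}\big).
\end{equation*}

The diagonal entries of $\Delta_N^{1/2}$ lie in $[\frac12,2]$, because $\frac12\Delta_N\leq\Delta_N^{1/2}\leq2$. Also, $(v_r,\Delta_N^{1/2}v_r)\leq\|v_r\|\|\nabla v_r\|\leq C$ for all $r$. The upper bound on $S$ in \eqref{eq:twosided} therefore gives
\begin{equation*}
 \E(X_i+Y_i)^2\leq C_1,\qquad\text{with $C_1$ independent of $M$.}
\end{equation*}

On $\Z$, the square root of the Laplacian has entries $-4/(\pi(4k^2-1))$ at distance $k\geq1$. By the method of images, the corresponding entries of $\Delta_N^{1/2}$ are at most $-1/(\pi k^2)$, and its rows sum to zero. The lower bound on $S$ in \eqref{eq:twosided} then gives
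\begin{equation*}
 \E X_i^2\geq c\sum_{2r_j\leq u\leq Mr_j}\ \sum_{-u\leq u'<0}\frac1{(u-u')^2}\geq c\log(M/2).
\end{equation*}
Fix $M$ so that the right--hand side is at least $C_1+1$. From now on, constants may depend on $M$. For large $L$, the number $N$ of pairs $i$ is at least $cL^{d-1}\log L$.

Let $\bar X_i:=\E[X_i\mid n^-]$. Since $-Y_i$ is a function of $n^-$, we have $\E(X_i-\bar X_i)^2\leq C_1$, and so
\begin{equation}\label{eq:predict}
 \E\bar X_i^2\geq1.
\end{equation}

\subsection{Summing over lines and scales}
Given coefficients $b_i\in[-1,1]$, apply Lemma~\ref{th:exp} to
\begin{equation*}
 a(t):=\tfrac12\sum_{i=(j,y)}b_i\,\e^{-t/r_j}f_j^+\otimes\one_{\{y\}}.
\end{equation*}
The functions $f_j^+$ have disjoint supports, as do their gradients. They satisfy $\|f_j^+\|^2\leq Cr_j$, $\|\nabla f_j^+\|^2\leq C/r_j$ and $|\nabla f_j^+|\leq1/r_j\leq2^{-d}$. The operator $\nabla_2\cdots\nabla_d$ has norm at most $2^{d-1}$ on both $\ell^2$ and $\ell^\infty$. The lemma therefore applies, and gives
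\begin{equation}\label{eq:subgauss}
 \log\E\exp\Big(\sum_ib_iX_i\Big)\leq C_2\sum_ib_i^2.
\end{equation}
In particular, $\E\bar X_i^4\leq\E X_i^4\leq C$. By \eqref{eq:predict} and H\"older's inequality, $\E|\bar X_i|\geq c_1$ for some $c_1>0$.

For $0<\lambda\leq1$, consider
\begin{equation*}
 G(n^+,n^-):=\lambda\sum_iX_i(n^+)\operatorname{sign}\bar X_i(n^-).
\end{equation*}
Under the joint law of $n^+$ and $n^-$, its mean is $\lambda\sum_i\E|\bar X_i|\geq c_1\lambda N$. Under the product of the marginal laws, conditioning on $n^-$ and using \eqref{eq:subgauss} shows that $\e^G$ has mean at most $\e^{C_2\lambda^2N}$. The variational formula for relative entropy now gives
\begin{equation*}
 I\geq(c_1\lambda-C_2\lambda^2)N.
\end{equation*}
Choosing $\lambda$ small and using \eqref{eq:MI} completes the proof of Theorem~\ref{th:ent}.\qed

\end{document}
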